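\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,bm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}

\title[Colour Fluctuations in Every Dimension]{Nonequilibrium Density Fluctuations for the Zero Range Process with Colour in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the symmetric nearest neighbour zero range process with $k$ colours on the $d$-dimensional torus, started from local equilibrium. For every $d$ we prove that the density fluctuation fields converge in the Skorokhod space to a system of generalized Ornstein-Uhlenbeck processes. The jump rate satisfies only the usual Lipschitz and weak monotonicity conditions, so the process need not be attractive. The fields are centred at their mean. They may be centred at the hydrodynamic profile when $d\le3$, and in general only then.
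\end{abstract}

\section{Introduction}

In the zero range process, particles move on the torus $\bb T^d_N=(\bb Z/N\bb Z)^d$ at rates which depend only on the occupation of the site they leave. A site holding $j$ particles sends one of them, chosen uniformly, to each neighbour at rate $c(j)/2$. Each particle carries one of $k$ colours, which has no effect on its motion. We write $\eta_t(x)\in\bb N^k$ for the colour counts at the site $x$.

Under diffusive scaling the colour densities $\bm\rho=(\rho^1,\dots,\rho^k)$, with sum $\rho$, follow the equation
\begin{equation}\label{hydro}
\partial_t\bm\rho=\tfrac12\Delta\bm\varphi(\bm\rho),\qquad \varphi_i(\bm\rho)=S(\rho)\rho^i .
\end{equation}
Here $S(\rho)=\varphi(\rho)/\rho$ is the self diffusion coefficient and $\varphi(\rho)$ is the equilibrium mean of $c$. The Jacobian of $\bm\varphi$ is the colour diffusion matrix $D^{ij}=S(\rho)\delta_{ij}+S'(\rho)\rho^i$.

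Our subject is the central limit theorem which accompanies \eqref{hydro}. Let $\mu_0$ be the local equilibrium product measure with profile $\bm\rho(0,\cdot)$, and let $\bar\rho^N_t(x)$ be the mean of $\eta_{tN^2}(x)$ for the process started from $\mu_0$. For $f:\bb T^d\to\bb R^k$ set
\[
\langle Y^N_t,f\rangle=N^{-d/2}\sum_{x\in\bb T^d_N}f(x/N)\cdot\big[\eta_{tN^2}(x)-\bar\rho^N_t(x)\big].
\]
Let $g_N=N$ if $d=1$, and $g_N=1$ if $d\ge2$.

\begin{thm}\label{main}
Let $d,k\ge1$, $T>0$ and $m>3+d/2$, and make the assumptions of Section \ref{assume}.
\begin{enumerate}
\item[(a)] $Y^N$ converges weakly in $D([0,T],\mc H_{-m}^k)$ to the solution of
\begin{equation}\label{OU}
dY^i_t=\tfrac12\Delta\big(D(\bm\rho)Y_t\big)^i\,dt+\operatorname{div}\big(\sqrt{\varphi_i(\bm\rho)}\,d\mc W^i_t\big),\qquad 1\le i\le k,
\end{equation}
started from the limit $Y_0$ of $Y_0^N$. The $\mc W^i$ are independent cylindrical Brownian motions on $L^2(\bb T^d;\bb R^d)$, independent of $Y_0$.
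\item[(b)] For every $\varepsilon>0$ there is $C$ such that, for all $t\le T$ and all $f$,
\[
\Big|N^{-d}\sum_xf(x/N)\cdot\big[\bar\rho^N_t(x)-\bm\rho(t,x/N)\big]\Big|\le C\|f\|_{C^3}N^{-2+\varepsilon}g_N .
\]
Hence, if $d\le3$, part (a) also holds with $\bm\rho(t,x/N)$ in place of $\bar\rho^N_t(x)$.
\end{enumerate}
\end{thm}

The exponent $2$ in (b) and the restriction $d\le3$ in its last sentence are sharp. Take $k=1$, $c(j)=j$ and $\rho(0,u)=2+\cos2\pi u_1$. The amplitude of the cosine at time $t$ is $e^{-2\pi^2t}$ for $\rho$, and $e^{-tN^2(1-\cos(2\pi/N))}$ for $\bar\rho^N$. The two differ by order $N^{-2}$.

Equilibrium fluctuations for the zero range process go back to Brox and Rost \cite{BR}. Out of equilibrium, Ferrari, Presutti and Vares \cite{FPV} treated the constant rate in dimension one. Jankowski \cite{J} obtained \eqref{OU} for $d=1$, adapting the argument of Chang and Yau \cite{CY} for the Ginzburg-Landau model. For $k\ge2$ that work needs an extra condition (E) on the rate, which holds for instance when $c$ is eventually linear.

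In higher dimensions, Jara and Menezes \cite{JM} treated weakly asymmetric exclusion for $d\le3$ by sharpening Yau's relative entropy method. Landim and Sethuraman \cite{LS} recently treated gradient exclusion processes for $d\le3$, with convergence in $L^1$ in time, and they list $d\ge4$ as an open problem. Duality gives every dimension for symmetric simple exclusion \cite{Ra}, whose hydrodynamic equation is linear. We know of no earlier result in $d\ge4$ for a lattice gas with nonlinear diffusion. For the general conjecture see \cite[Conjecture II.3.6]{Sp}.

Theorem \ref{main} removes both condition (E) and the restriction on the dimension. In one respect it asks for more than \cite{J,LS}. We take a smooth positive profile, and an initial law with entropy $O(\log N)$ relative to $\mu_0$, whereas those papers allow initial laws much farther from $\mu_0$. We also do not treat the empirical measure of particle paths discussed in \cite{J}.

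The main step is the Boltzmann-Gibbs principle. The global relative entropy method needs an entropy of order $o(N^{d/2})$, and its error is of order at least $N^{d-2}$; this is what stops it at $d=3$. We use entropy only in boxes whose side is a small power of $N$. We then express the nonlinear error through polynomials in the local fluctuation fields, and these polynomials through new nonlinear errors. Each round gains a fixed power of $N$, so finitely many rounds suffice in any dimension.

Several ideas are borrowed. Localizing an energy by conditioning on nested boxes comes from Fritz \cite{Fz} for entropy, and from Janvresse, Landim, Quastel and Yau \cite{JLQY} for $L^2$. Giunti, Gu and Mourrat \cite{GGM} use it to prove a Caccioppoli inequality. Deducing approximate finite dimensionality from Caccioppoli and Poincar\'e inequalities follows Colding and Minicozzi \cite{CM} and Kleiner \cite{Kl}. The use of the logarithmic Sobolev inequality in Lemma \ref{cyl} follows \cite{CY,J}. The truncated hierarchy is in the spirit of the correlation function method of \cite{FPV}.

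Sections \ref{sec:not} and \ref{sec:pre} contain the notation, the assumptions and some preliminary results. Section \ref{sec:loc} proves a local equilibrium principle, Section \ref{sec:BG} the Boltzmann-Gibbs principle, and Section \ref{sec:end} Theorem \ref{main}.

\section{Notation and Assumptions}\label{sec:not}

\subsection{Notation}
Distances between sites are taken in the supremum norm, and $x\sim y$ runs over ordered pairs of nearest neighbours. We write $\Delta_1$ for the lattice Laplacian, $\mc F_U$ for the $\sigma$-field generated by the configuration in $U$, and $\mc H_m$ for the Sobolev space on $\bb T^d$.

Constants $C$ may change from line to line but never depend on $N$, and $\lambda_N$ denotes any quantity bounded by $C\log^CN$. All estimates are for $N$ large. A quantity is \emph{negligible} if it is $O(N^{-K})$ for every $K$. An event holds \emph{with overwhelming probability} if its complement has negligible probability.

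\subsection{The Model}
For $\bm n\in\bb N^k$ let $|\bm n|=\sum_in_i$ and $c_i(\bm n)=n_ic(|\bm n|)/|\bm n|$, with $c_i(0)=0$. The generator is
\[
\mc LF(\eta)=\frac12\sum_{x\sim y}\sum_{i}c_i(\eta(x))\big[F(\eta-\delta^i_x+\delta^i_y)-F(\eta)\big],
\]
where $\delta_x^i$ is one particle of colour $i$ at $x$. We put $\nabla^i_xF(\eta)=F(\eta+\delta^i_x)-F(\eta)$.

Under the product measure $\mu_{\bm\rho}$, a site holds $j$ particles with probability proportional to $\varphi^j/(c(1)\cdots c(j))$, where $\varphi=\varphi(\rho)$ makes the mean equal to $\rho$. The colours are independent with probabilities $\rho^i/\rho$. Then
\begin{equation}\label{palm}
E_{\mu_{\bm\rho}}[c_i(\eta(x))F(\eta)]=\varphi_iE_{\mu_{\bm\rho}}[F(\eta+\delta^i_x)].
\end{equation}
This is an exponential family with parameters $\log\varphi_i$. Hence $D\chi=\operatorname{diag}(\varphi_i)$, where $\chi$ is the covariance matrix of $\eta(x)$.

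For a box $B$ let $\bm n_B=\sum_{x\in B}\eta(x)$, and let $\nu_{B,\bm n}$ be $\mu_{\bm\rho}$ conditioned on $\bm n_B=\bm n$. The letter $\mu$ denotes a product measure of the above type whose density is constant on each connected component of the region under study. The symbols $E$, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\mu$. The Dirichlet form of the bonds in $U$ is
\[
\mc D_U(F)=\frac14\sum_{x\sim y\in U}\sum_i\varphi_i\|\nabla^i_xF-\nabla^i_yF\|^2 .
\]

\subsection{Assumptions}\label{assume}
The rate satisfies $c(0)=0$, $c(j)>0$ for $j\ge1$, and
\begin{itemize}
\item[(LG)] $\sup_j|c(j+1)-c(j)|<\infty$;
\item[(M)] $\inf_j\{c(j+k_0)-c(j)\}>0$ for some $k_0\ge1$.
\end{itemize}
These imply $j/C\le c(j)\le Cj$. On the initial profile and the initial law $\pi^N$ we assume:
\begin{itemize}
\item[(D)] $\bm\rho(0,\cdot)$ is smooth and its components are strictly positive;
\item[(H)] $H(\pi^N|\mu_0)\le C\log N$;
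\item[(F)] $Y^N_0$ converges in law in $\mc H^k_{-m}$.
\end{itemize}
The choice $\pi^N=\mu_0$ satisfies (H) and (F).

The total density solves a uniformly parabolic scalar equation, and given $\rho$ each $\rho^i$ solves a linear one. So $\bm\rho$ is smooth and positive. We fix a compact convex set $\mc K\subset(0,\infty)^k$ containing a neighbourhood of its range.

\subsection{Local Fields}
Until Section \ref{sec:end} we use microscopic variables, $t\le T_N=TN^2$, and $\bb P$ is the law of the process started from $\mu_0$. Let $\rho_t(y)=\bm\rho(t/N^2,y/N)$ and $D_t=D(\rho_t)$, and let $\mu_t$ be the product measure with profile $\rho_t$. Define
\[
\bar\eta_t(y)=\eta(y)-\rho_t(y),\qquad V_t(y)=\bm c(\eta(y))-\bm\varphi(\rho_t(y))-D_t(y)\bar\eta_t(y),
\]
where $\bm c=(c_i)$. Along the process these are evaluated at $\eta=\eta_t$. By \eqref{palm}, $V_t(y)$ is orthogonal in $L^2(\mu_t)$ to the constants and to $\eta(y)$.

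An \emph{$(x,\ell)$-bump} is a $C^3$ function $h:\bb R^d/N\bb Z^d\to\bb R^k$, supported within distance $\ell$ of $x$, with $|\partial^\alpha h|\le\ell^{-d/2-|\alpha|}$ for $|\alpha|\le3$. We write $\xi_t(h)=\sum_yh(y)\cdot\bar\eta_t(y)$. An \emph{$(x,\ell)$-error} at time $t$ is a sum
\[
W=\sum_{|y-x|\le\ell}\big[w(y)\cdot V_t(y)+\ell^{-1/4}w'(y)\cdot\bar\eta_t(y)\big],\qquad |w|,|w'|\le\ell^{-d/2}.
\]
Weights are always deterministic, and measurable in any time parameter.

For a cube $B$ let $\zeta_B=|B|^{-1/2}\sum_{y\in B}\bar\eta_t(y)$. Given $\kappa>0$, fix a smooth function with values in $[0,1]$, supported in the unit cube, whose squared $L^2$ distance from the indicator of that cube is at most $\kappa$. Let $\psi_B$ be its rescaling to $B$, and set $\zeta'_B=|B|^{-1/2}\sum_y\psi_B(y)\bar\eta_t(y)$. Each component of $\zeta_B'$ is a constant multiple of some $\xi_t(h)$, with $h$ a bump on the scale of $B$.

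\section{Preliminary Results}\label{sec:pre}

We often use Bernstein's inequality. Under a product measure with densities in $\mc K$, let $X=\sum_yw(y)X_y$, where the $X_y$ are centred one-site functions of uniformly linear growth. Then
\begin{equation}\label{bern}
P(|X|>a)\le2\exp\big\{-C^{-1}\min(a^2/\|w\|_2^2,\ a/\|w\|_\infty)\big\}.
\end{equation}

\subsection{Spectral Inequalities}
We quote two results. Under (LG) and (M), the colour-blind canonical measures on a cube of side $a$ in $\bb Z^d$ satisfy $\operatorname{Ent}(F^2)\le Ca^2\mc D(F)$, uniformly in the number of particles \cite[Theorem 2.1]{DPP}. The uniform measure on words of length $n$ with prescribed letter counts $n_i\ge1$ satisfies
\begin{equation}\label{slice}
\operatorname{Ent}(F^2)\le\frac Cn\log\Big(\frac n{\min_i n_i}\Big)\sum_{l<l'}E\big[(F^{l,l'}-F)^2\big],
\end{equation}
where $F^{l,l'}$ is $F$ evaluated after exchanging the letters in places $l$ and $l'$ \cite{Sa}.

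Given disjoint cubes $B$ of a common side $a$, let $\Pi$ be conditional expectation under $\mu$ given all the $\bm n_B$ and the configuration outside the cubes. Let $\mc G$ be the event that $\bm n_B/|B|\in\mc K$ for every $B$.

\begin{lem}[Logarithmic Sobolev Inequality]\label{lsi}
If $U$ contains the cubes, then
\[
E\big[\bm 1_{\mc G}F^2\log(F^2/\Pi F^2)\big]+\|\bm 1_{\mc G}(F-\Pi F)\|^2\le Ca^2\mc D_U(F).
\]
\end{lem}

\begin{proof}
The inequality for entropy tensorizes and implies the one for variance. So it is enough to consider one measure $\nu_{B,\bm n}$ with $\bm n/|B|\in\mc K$.

Condition on the colour-blind configuration. The entropy of the conditional expectation of $F^2$ is at most $Ca^2\mc D(F)$, by \cite{DPP} and the convexity of $(s,t)\mapsto(\sqrt s-\sqrt t)^2$. The conditional law of the colours is uniform, so \eqref{slice} bounds the remaining entropy, and the logarithm there is bounded.

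Label the $n=|\bm n|$ particles. Their positions have law proportional to $\prod_x\prod_{j\le|\eta(x)|}j/c(j)$. Given all other positions, the law of the positions of particles $l$ and $l'$ is therefore comparable, within a constant factor, to the uniform law on $B\times B$. The Poincar\'e inequality for two independent walks in $B$ gives
\[
E[(F^{l,l'}-F)^2]\le Ca^2(\mc D^l+\mc D^{l'}),
\]
where $F^{l,l'}$ now exchanges the two particles and $\mc D^l$ is the part of the Dirichlet form due to jumps of particle $l$. Summing over $l,l'$ and dividing by $n$ completes the proof.
\end{proof}

\begin{lem}\label{site}
For $\bm\rho\in\mc K$ and a function $F$ of one site,
\[
\operatorname{Var}(F)\le C\sum_iE[(\nabla^iF)^2],\qquad|\operatorname{Cov}(\eta^j,F)|\le C\sum_iE|\nabla^iF|.
\]
\end{lem}

\begin{proof}
Add the $n=|\eta|$ particles one at a time, with independent colours. This writes $F(\eta)-F(0)$ as a sum of $n$ gradients. Since $\mu(n=l+1)\le C\mu(n=l)/(l+1)$, we have $E[(1+n)\bm 1_{n>l}]\le C\mu(n=l)$ for all $l$. Apply this to $E[(F-F(0))^2]$, after Cauchy-Schwarz, and to $E[(1+n)|F-F(0)|]$.
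\end{proof}

\subsection{Equivalence of Ensembles}

\begin{lem}\label{ens}
Let $B\subset\bb T_N^d$ be a large cube, and let $\bm\rho$ and $\bm\varrho=\bm n/|B|$ lie in $\mc K$.
\begin{enumerate}
\item[(a)] $-\log\mu_{\bm\rho}(\bm n_B=\bm n)\le C\log N+C|B||\bm\varrho-\bm\rho|^2$.
\item[(b)] For $y\in B$, $|E_{\nu_{B,\bm n}}V_t(y)|\le C|\bm\varrho-\rho_t(y)|^2+C/|B|$.
\item[(c)] Let $X$ be $\sum_{y\in B}w(y)\cdot V_t(y)$, with $|w|\le1$, minus its mean under $\nu_{B,\bm n}$. Then $\log E_{\nu_{B,\bm n}}e^{\lambda X}\le C\lambda^2|B|\log^2N$ for $|\lambda|\le(C|B|^{1/2}\log N)^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
The local limit theorem gives $\mu_{\bm\varrho}(\bm n_B=\bm n)\ge|B|^{-k/2}/C$, and exponential tilting gives (a). Combining the same lower bound with \eqref{bern} under $\mu_{\bm\varrho}$ shows that $X$ has exponential tails on the scale $|B|^{1/2}\log N$. This gives (c).

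The canonical mean of $c_i$ is $n_i/|\bm n|$ times the colour-blind canonical mean of $c$. The latter equals $\varphi(|\bm n|/|B|)+O(1/|B|)$ by \cite[Appendix 2, Corollary 1.7]{KL}. Taylor's formula now gives (b).
\end{proof}

\subsection{The Linearized Equation}
Fix $t\le T_N$ and an $(x,\ell)$-bump $h$. For $s\le t$ let $h_s$ solve
\begin{equation}\label{back}
\partial_sh_s+\tfrac12D_s^T\Delta h_s=0,\qquad h_t=h,
\end{equation}
and write $u=t-s$. The eigenvalues of $D$ are among $S(\rho)$ and $\varphi'(\rho)$, so the system is uniformly parabolic. Its fundamental matrix and the derivatives of that matrix obey Gaussian bounds \cite[Chapter 9]{Fr}. Hence, for $|\alpha|\le3$,
\begin{equation}\label{kern}
\begin{gathered}
|\partial^\alpha h_s(y)|\le C\ell^{d/2}(\ell^2+u)^{-|\alpha|/2}G_u(y-x),\\
G_u(z)=(\ell^2+u)^{-d/2}e^{-|z|/(C\sqrt{\ell^2+u})}.
\end{gathered}
\end{equation}
For $u\le\ell^2$ one applies the Gaussian bound to the system satisfied by $(\ell^{|\alpha|}\partial^\alpha h_s)_{|\alpha|\le3}$, which has the same principal part. Note that $\sum_zG_u(z)\le C$.

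Since $\mc L\eta(y)=\frac12\Delta_1\bm c(\eta(y))$, summation by parts gives
\begin{equation}\label{drift}
\begin{split}
(\partial_s+\mc L)\xi_s(h_s)=\frac12\sum_y\big[&\Delta_1h_s\cdot V_s+D_s^T(\Delta_1-\Delta)h_s\cdot\bar\eta_s\\
&+h_s\cdot(\Delta_1-\Delta)\bm\varphi(\rho_s)\big].
\end{split}
\end{equation}
Let $1\le\ell'\le C\ell$. Using partitions of unity made of all lattice translates of one function, we obtain from \eqref{kern} and \eqref{drift}
\begin{align}
h_s&=C\sum_zG_u(z)h_{s,z},\label{dec1}\\
(\partial_s+\mc L)\xi_s(h_s)&=\frac{C(\ell/\ell')^{d/2}}{\ell^2+u}\sum_zG_u(z)W_{s,z}+O(\ell^{d/2}N^{-4}).\label{dec2}
\end{align}
Here $h_{s,z}$ is an $(x+z,\ell)$-bump, $W_{s,z}$ is an $(x+z,\ell')$-error, and the last term is deterministic.

\subsection{Nested Boxes}\label{nest}
Given $n$ sites and integers $\ell\ge1$ and $R\ge10$, there are an integer $r_0\in[2\ell,2\ell(11R)^{n-1}]$ and a subset of the sites, called centres, with two properties. Every one of the $n$ sites is within $r_0-2\ell$ of a centre, and the centres are more than $10Rr_0$ apart. Indeed, start from $r_0=2\ell$, and whenever two centres are too close, delete one and multiply $r_0$ by $11R$.

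For $j\le Rr_0$ let $U_j$ be the union of the cubes of radius $j$ about the centres. These cubes are disjoint. A bond joins $U_j$ to its complement for at most one $j$.

\section{Local Equilibrium Principle}\label{sec:loc}

Set $b=\lfloor N^{1/(10d)}\rfloor$. The following result allows us to transfer equilibrium estimates to the process at a polynomial cost.

\begin{prop}\label{LEP}
For all $n$ and $K$ there is $C$ such that, for every $t\le T_N$, every union $U$ of $n$ cubes of radius at most $b$, and every $\mc A\in\mc F_U$,
\[
\bb P(\eta_t\in\mc A)\le N^{-K}+N^C\mu_t(\mc A).
\]
Moreover, with overwhelming probability, $|\eta_t(y)|\le\log^3N$ for all $t\le T_N$ and all $y$.
\end{prop}

Fix $n$ and let $L=b^{1+1/(10d)}$. Small constants $\theta$ and $\kappa$, depending on $n$, will be chosen in the proof of Lemma \ref{ent}. A large constant $A$ will be chosen last. Let $\sigma$ be the first time at which one of the following fails:
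\begin{itemize}
\item[(S1)] $|\zeta_B|\le\log^2N$ for all cubes of side at most $b$;
\item[(S2)] $|\zeta'_B|\le A\sqrt{\log N}$ for all cubes of side between $\theta b$ and $L$.
\end{itemize}
Before $\sigma$, every site holds at most $C\log^2N$ particles, and every cube of side $q=\lceil\log^4N\rceil$ has bounded density. Every cube of side between $b^{1/2}$ and $L$ has density within $o(1)$ of the profile; for large cubes this follows by tiling.

\subsection{Local Entropy}
Fix $t$ and $n$ sites, and apply Section \ref{nest} with $\ell=b$ and $R=\lfloor b^{1/(20dn)}\rfloor$. Then $Rr_0\le L$. On each cube of $U_{Rr_0}$ let $\mu$ have the density that $\rho_t$ takes at the centre. For $|s-t|\le L^2$, the restrictions of $\mu_s$ and $\mu$ to $U_{Rr_0}$ have ratio $1+o(1)$ on configurations satisfying (S1).

Let $\mc B\subset\{\sigma>t\}$ be an event with $\bb P(\mc B)\ge N^{-K}$, and let $\bb Q=\bb P(\cdot|\mc B)$. Let $f_j=f_j(s)$ be the density, with respect to $\mu$, of the $\bb Q$-law of $\eta_s$ in $U_j$. Put
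\[
\sH_j(s)=E[f_j\log f_j],\qquad\sD_j(s)=\mc D_{U_j}(\sqrt{f_j}).
\]
Both are nondecreasing in $j$. With $I_r=[(t-r^2)^+,t]$, define
\begin{equation}\label{energy}
\mc E(r)=\sup_{s\in I_r}\sH_r(s)+\int_{I_r}\sD_r(s)\,ds .
\end{equation}

\begin{lem}\label{ent}
There are $\theta$ and $\kappa$, not depending on $A$ or $K$, such that $\mc E(r_0)\le C(A,K)\log N$.
\end{lem}

\begin{proof}
Let $r_0\le r\le Rr_0/3$ and $\epsilon>0$. A bar denotes the average over $r\le j<2r$.

\emph{Step 1: entropy production.} Let $\Psi_s=\frac1{4r}\sum_{j=r}^{2r-1}\log f_j(s)$. Under $\bb Q$ the $f_j$ have finite support and are Lipschitz in $s$. Where they vanish, one replaces $f_j$ by $f_j+\epsilon'$ in this step and the next, and then lets $\epsilon'\to0$.

For $s_1\le s_2$ in $I_{2r}$, the exponential of
\[
\Psi_{s_2}(\eta_{s_2})-\Psi_{s_1}(\eta_{s_1})-\int_{s_1}^{s_2}e^{-\Psi}(\partial_s+\mc L)e^\Psi\,ds
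\]
has $\bb P$-mean at most one. Also $H(\bb Q|\bb P)\le K\log N$ and $E_{\bb Q}[\partial_s\Psi]=0$. The entropy inequality gives
\[
\tfrac14\big[\bar\sH(s_2)-\bar\sH(s_1)\big]\le K\log N+\int_{s_1}^{s_2}E_{\bb Q}[e^{-\Psi}\mc Le^\Psi]\,ds .
\]

Consider a jump across a bond $e$, and mark values after the jump with a prime. Let $\alpha=1/(2r)$. By convexity of the exponential,
\[
e^{\Psi'-\Psi}-1\le\frac1{2r}\sum_{j:\,e\subset U_j}\big(\sqrt{f_j'/f_j}-1\big)+\frac12\big((f'_{j(e)}/f_{j(e)})^\alpha-1\big).
\]
Here $j(e)$ is the index, if there is one, for which $e$ leaves $U_j$. The first sum contributes $-\frac12\bar\sD$ to $E_{\bb Q}[e^{-\Psi}\mc Le^\Psi]$.

For a bond from $x\in U_j$ to $y\notin U_j$, and a colour $i$, set
\[
v=\frac{f_j(\eta+\delta_x^i)}{f_j(\eta)},\qquad\gamma_y=\frac{E_{\bb Q}[c_i(\eta(y))|\mc F_{U_j}]}{\varphi_i}.
\]
By \eqref{palm}, the jumps in the two directions together contribute $\frac14\varphi_iE[f_j\Theta]$, where $\Theta=(v^\alpha-1)(\gamma_y-v^{1-\alpha})$.

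\emph{Step 2: the boundary terms.} Write $\gamma=\gamma_y$, so that $\gamma\le C\log^2N$. We claim that
\begin{equation}\label{theta}
\Theta\le\epsilon(\sqrt v-\sqrt\gamma)^2+C_\epsilon\alpha^2(\sqrt\gamma-1)^2\log^2(2+\gamma).
\end{equation}
Indeed, $\Theta$ is positive only when $v$ lies between $1$ and $\gamma^{1/(1-\alpha)}$. In that range
\[
\Theta=(v^\alpha-1)(\gamma-v)+v^{1-\alpha}(v^\alpha-1)^2 .
\]
If $\gamma>1$, use $v\le C\gamma$ and $v^\alpha-1\le C\alpha\log\gamma$. If $\gamma<1$, use $1-v^\alpha\le\alpha|\log v|$, $v-\gamma\le2\sqrt v|\sqrt v-\sqrt\gamma|$, and $v^{1-\alpha}\log^2v\le C(1-v)^2\le C(1-\gamma^2)^2$. In both cases Young's inequality gives \eqref{theta}.

We multiply \eqref{theta} by $f_j$, integrate, and sum over $j,x,y,i$. Put $p_z=E[f_{3r}(\eta+\delta^i_z)|\mc F_{U_j}]^{1/2}$. Then $p_x^2=f_jv$, and $p_z^2=f_j\gamma_z$ for $z\notin U_j$. By convexity,
\begin{equation}\label{pz}
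\|p_z-p_{z'}\|^2\le C\mc D_{\{z,z'\}}(\sqrt{f_{3r}})\qquad\text{for }z\sim z'.
\end{equation}
So the first term of \eqref{theta} sums to at most $C\epsilon\sD_{3r}$.

By the entropy inequality, $(\sqrt{\gamma_y}-1)^2$ is at most a constant times the relative entropy of the conditional law of $\eta(y)$ given $\mc F_{U_j}$. Relative entropy with respect to a product measure is superadditive. Hence
\[
\sum_yE[f_j(\sqrt{\gamma_y}-1)^2]\le C(\sH_{j+1}-\sH_j).
\]
The part of the second term of \eqref{theta} on which $\gamma$ is bounded by a constant therefore sums to at most $C_\epsilon r^{-2}\sH_{2r}$.

To handle large $\gamma$, take a cube of side $q$ which contains $y$ and misses $U_j$. Its density is bounded under $\bb Q$, so $\min_z\gamma_z\le C_0$ over this cube, for some constant $C_0\ge1$. On $\{\gamma_y>4C_0\}$ it follows that
\[
f_j(\sqrt{\gamma_y}-1)^2\le4\max_z(p_y-p_z)^2 .
\]
By \eqref{pz}, this part sums to at most $C_\epsilon\alpha^2\lambda_N\sD_{3r}\le\epsilon\sD_{3r}$.

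We have shown that
\begin{equation}\label{flux}
\bar\sH(s_2)-\bar\sH(s_1)+\int_{s_1}^{s_2}\sD_r\le4K\log N+\int_{s_1}^{s_2}\big(C\epsilon\sD_{3r}+C_\epsilon r^{-2}\sH_{2r}\big).
\end{equation}
If $t\ge2r^2$, average this over $s_1\in[t-2r^2,t-r^2]$. Otherwise take $s_1=0$, where $\sH_{2r}(0)\le K\log N+1$. In both cases we obtain the Caccioppoli inequality
\begin{equation}\label{cacc}
\mc E(r)\le C(K)\log N+C\epsilon\,\mc E(3r)+C_\epsilon r^{-2}\int_{I_{2r}}\sH_{2r}\,ds .
\end{equation}

\emph{Step 3: iteration.} Cover $U_{2r}$ by at most $C\theta^{-d}$ disjoint cubes $B\subset U_{3r}$ of side $\lceil\theta r\rceil$. The event $\mc G$ holds $\bb Q$-almost surely. Split the entropy into that of the counts $\bm n_B$ and the conditional entropy given the counts. Lemmas \ref{lsi} and \ref{ens}(a) give
\[
\sH_{2r}\le C\theta^2r^2\sD_{3r}+C\sum_B\big(\log N+E_{\bb Q}|\zeta_B|^2\big).
\]
Let $X=|\zeta_B-\zeta_B'|$. Under $\bb Q$ we have $X=o(|B|^{1/2})$. By \eqref{bern},
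\[
E\exp\{X^2\bm 1_{X\le\kappa|B|^{1/2}}/(C\kappa)\}\le C.
\]
So the entropy inequality gives $E_{\bb Q}X^2\le C\kappa(\sH_{3r}+1)$. Together with (S2) this yields
\[
r^{-2}\int_{I_{2r}}\sH_{2r}\,ds\le C(\theta^2+\theta^{-d}\kappa)\mc E(3r)+C(A,\theta)\log N .
\]

Choose $\theta$, and then $\kappa$, so small that \eqref{cacc} becomes
\[
\mc E(r)\le C\epsilon\,\mc E(3r)+C(A,K)\log N .
\]
By (S1), $\mc E(r)\le\lambda_NL^{d+2}\le N$ for $r\le Rr_0$. We may iterate at least $(\log N)/C$ times starting from $r_0$. For $\epsilon$ small, depending on $n$ but not on $A$ or $K$, the lemma follows.
\end{proof}

\subsection{Averages of Errors}

\begin{lem}\label{cyl}
Let $W_s$, $s\in I_b$, be $(x,b)$-errors. Then
\[
\bb P\Big(\sigma>t,\ \Big|b^{-2}\int_{I_b}W_s(\eta_s)\,ds\Big|>b^{-1/5}\Big)
\]
is negligible, uniformly in $x$, $t$ and the weights.
\end{lem}

\begin{proof}
Suppose that for one choice of sign, say the positive one, the event has probability at least $N^{-K}$. Condition on it and apply Lemma \ref{ent} with all $n$ sites equal to $x$, so that $r_0=2b$.

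By \eqref{bern} and the entropy inequality, the part of $W_s$ involving $\bar\eta$ has $\bb Q$-mean at most $Cb^{-1/4}\log N$. Let $X$ be the part involving $V$. Cover its support by disjoint cubes of side $\lfloor b^{3/4}\rfloor$ inside $U_{2b}$. By (S1) and Lemma \ref{ens}(b), $|\Pi X|\le\lambda_Nb^{d/2-3d/4}$ under $\bb Q$.

Apply the entropy inequality conditionally on the counts, with parameter $b^{-1/4}$. Lemmas \ref{lsi} and \ref{ens}(c) give
\[
E_{\bb Q}[X-\Pi X]\le Cb^{1/4}b^{3/2}\sD_{2b}(s)+Cb^{-1/4}\log^2N .
\]
Since $\int_{I_b}\sD_{2b}\le C\log N$, the $\bb Q$-mean of $b^{-2}\int_{I_b}W_s\,ds$ is at most $\lambda_Nb^{-1/4}$. This contradicts the definition of $\bb Q$.
\end{proof}

\subsection{Proof of Proposition \ref{LEP}}
We first show that, given $K$, we can choose $A$ so that
\begin{equation}\label{sig}
\bb P(\sigma\le T_N)\le N^{-K}.
\end{equation}
With overwhelming probability there are at most $CN^d$ particles. So, outside an event of probability $o(N^{-K})$, each interval of a time grid of mesh $N^{-K-2d-3}$ contains at most one jump. A jump changes each $\zeta_B$ and $\zeta_B'$ by at most one. Also $\sigma>0$ with the required probability, by \eqref{bern}. It is thus enough to prove the following, for any given $K'$ and a suitable $A$: for fixed $t$ and $B$, the probability that $\sigma>t$ and that the quantity in (S1) or (S2) exceeds half its bound at time $t$ is at most $N^{-K'}$.

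For (S1), suppose not, and condition on the event. Lemma \ref{ent}, \eqref{bern} and the entropy inequality give $E_{\bb Q}|\zeta_B|\le C\log N$. This is a contradiction.

For (S2), consider a bump $h$ of scale $\ell\in[\theta b,L]$, and write
\[
\xi_t(h)=\xi_0(h_0)+M_t+\int_0^t(\partial_s+\mc L)\xi_s(h_s)\,ds .
\]
The martingale $M$ has jumps of size at most $C\ell^{-d/2-1}$. By \eqref{kern} and the density bound on cubes of side $q$, its predictable variation up to $\sigma$ is at most
\[
C\int_0^\infty\ell^d(\ell^2+u)^{-1-d/2}\,du\le C,
\]
with $C$ independent of $A$. Freedman's inequality and \eqref{bern} show that $|\xi_0(h_0)|+|M_{t\wedge\sigma}|$ exceeds $a\sqrt{\log N}$ with probability at most $4N^{-a^2/C}$.

For the integral use \eqref{dec2} with $\ell'=b$, and cut $[0,t]$ into intervals of length $b^2$. On each interval, $(\ell^2+u)^{-1}G_u(z)$ is at most a constant times its value at the largest $u$, and we absorb the ratio into $W_{s,z}$. By Lemma \ref{cyl}, outside a negligible part of $\{\sigma>t\}$ the integral is at most
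\[
C(L/b)^{d/2}b^{-1/5}\log N+o(1)=o(1).
\]
Taking $A$ large proves \eqref{sig}, and with it the last assertion of the proposition.

Now let $\mc S$ be the set of configurations $\omega$ in $U$ for which
\[
\bb P(\sigma>t,\ \eta_t|_U=\omega)>N^{C}\mu_t(\omega).
\]
Suppose that $\mc B=\{\sigma>t,\ \eta_t|_U\in\mc S\}$ has probability at least $N^{-K}$. Conditioning on $\mc B$, we find $\sH_{r_0}(t)\ge C\log N-1$. For $C$ large this contradicts Lemma \ref{ent}. Therefore $\bb P(\eta_t\in\mc A)\le2N^{-K}+N^C\mu_t(\mc A)$, and $K$ is arbitrary. \qed

\medskip
The total number of particles has polynomially bounded moments. So Proposition \ref{LEP} and \eqref{bern} give, for every $p$, every time, and all bumps and errors of scale at most $b$,
\begin{equation}\label{mom}
\|\xi_t(h)\|_{L^p(\bb P)}+\|W\|_{L^p(\bb P)}+\|\eta_t(y)\|_{L^p(\bb P)}\le\lambda_N .
\end{equation}

\section{The Boltzmann-Gibbs Principle}\label{sec:BG}

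Fix $\varepsilon\in(0,1)$, and set $\beta=\varepsilon/(100d)$ and $\omega_N=N^{d/2-2+\varepsilon}g_N$.

\begin{thm}[Boltzmann-Gibbs Principle]\label{BG}
Let $\ell=\lceil N^\beta\rceil$ and $p\ge2$. Uniformly over measurable weights with $|w|,|w'|\le1$, the variable
\[
Z=N^{-d/2-2}\int_0^{T_N}\sum_y\big[w_t(y)\cdot V_t(y)+\ell^{-1/4}w'_t(y)\cdot\bar\eta_t(y)\big]dt
\]
satisfies $\|Z-\bb EZ\|_{L^p(\bb P)}\le C\ell^{-1/6}$ and $|\bb EZ|\le C\omega_N$.
\end{thm}

\subsection{Outline of Proof}
Consider a family $O=(O_{x,t})$ of functions of the configuration. Let
\[
\mc I(O)=N^{-d/2-2}\int_0^{T_N}\sum_xO_{x,t}(\eta_t)\,dt,
\]
and let $\mc I^\mu(O)$ be the same expression with $E_{\mu_t}O_{x,t}$ in place of $O_{x,t}(\eta_t)$. Define the seminorm
\[
[O]=\|\mc I(O)-\bb E\mc I(O)\|_{L^p(\bb P)}+\omega_N^{-1}|\bb E\mc I(O)-\mc I^\mu(O)| .
\]
It vanishes on families which do not depend on the configuration.

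Let $\mathsf P_n(\ell)$ be the supremum of $[O]$ over all families
\[
O_{x,t}=\xi_t(h^1_{x,t})\cdots\xi_t(h^l_{x,t}),\qquad l\le n,
\]
where $h^j_{x,t}$ is an $(x+z_j,\ell)$-bump. The shifts $z_j\in\bb T^d_N$ are arbitrary but do not depend on $x$ or $t$. Let $\mathsf W_n(\ell)$ be the same supremum with the last factor replaced by an $(x+z_l,\ell)$-error. Scales are integers throughout. We shall prove two bounds.

\begin{lem}\label{PW}
For $N^\beta\le\ell\le N^{3\beta}$ and every $n$, we have $\mathsf P_n(\ell)\le\lambda_N(\ell^{d/2}+\mathsf W_n(\ell))$.
\end{lem}

\begin{lem}\label{WP}
For every $n$ and $\delta\in(0,\beta)$ there is $n'$ such that, for $N^\beta\le\ell\le N^{2\beta}$,
\[
\mathsf W_n(\ell)\le1+\lambda_N\ell^{-1/4}\max_{\ell\le r\le\ell N^\delta}\mathsf P_{n'}(r).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{BG}]
The two lemmas give
\[
\mathsf W_n(r)\le r^{-1/5}\max_{r\le r'\le rN^\delta}\big((r')^{d/2}+\mathsf W_{n'}(r')\big).
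\]
By \eqref{mom} we always have $\mathsf W_n\le N^{d+3}$. Take $J=\lceil5(d+3)/\beta\rceil$ and $\delta=\beta/(15dJ)$, and iterate $J$ times starting from $n=1$ and $r=\ell$. The degree grows at each step, but $J$ does not depend on $N$. We get
\[
\mathsf W_1(\ell)\le C\ell^{-1/5}(\ell N^{J\delta})^{d/2}+\ell^{-J/5}N^{d+3}\le C\ell^{d/2-1/6}.
\]
Finally, $Z=\ell^{d/2}(2\ell+1)^{-d}\mc I(O)$ for a family $O$ of $(x,\ell)$-errors, and $\mc I^\mu(O)=0$.
\end{proof}

\subsection{From Polynomials to Errors}
The density of $\mu_s\mc L-\partial_s\mu_s$ with respect to $\mu_s$ is
\begin{equation}\label{U}
\mc U_s=\sum_{y,i}\Big[\frac{\Delta_1\varphi_i}{2\varphi_i}V^i_s+\frac{(\Delta_1-\Delta)\varphi_i}{2\varphi_i}(D_s\bar\eta_s)^i\Big](y),\qquad\varphi_i=\varphi_i(\rho_s).
\end{equation}
This follows from \eqref{palm}, \eqref{hydro} and the symmetry of $D^{ij}/\varphi_i$. The two coefficients are $O(N^{-2})$ and $O(N^{-4})$.

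\begin{proof}[Proof of Lemma \ref{PW}]
Take a family as in the definition of $\mathsf P_n$. For fixed $x$ and $t$, evolve each bump by \eqref{back}. Put $\Xi_s=\prod_j\xi_s(h^j_s)$ and $\dot\Xi_s=(\partial_s+\mc L)\Xi_s$. Then
\begin{align*}
O_{x,t}(\eta_t)&=\Xi_0(\eta_0)+M^{x,t}_t+\int_0^t\dot\Xi_s(\eta_s)\,ds,\\
E_{\mu_t}O_{x,t}&=E_{\mu_0}\Xi_0-\int_0^tE_{\mu_s}[\Xi_s\mc U_s]\,ds+\int_0^tE_{\mu_s}\dot\Xi_s\,ds,
\end{align*}
with $M^{x,t}$ a martingale. By \eqref{dec1} and \eqref{mom}, all moments of $\xi_s(h^j_s)$ are bounded by $\lambda_N$ under $\bb P$. They are bounded by constants under $\mu_s$.

\emph{The initial term and the martingale.} Fix $t$. By \eqref{kern}, resampling one site changes $\sum_x\Xi_0$ by at most $C\ell^{d/2}$ in $L^p$. Since $\mu_0$ is a product measure, Burkholder's inequality bounds the centred $L^p$ norm of this sum by $CN^{d/2}\ell^{d/2}$.

Similarly, a jump across a given bond at time $s=t-u$ changes $\sum_x\Xi_s$ by at most $\ell^{d/2}(\ell^2+u)^{-1/2}$ times a variable whose moments are bounded by $\lambda_N$. The Burkholder-Rosenthal inequality gives
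\[
\Big\|\sum_xM^{x,t}_t\Big\|_{L^p(\bb P)}\le\lambda_NN^{d/2}\ell^{d/2}.
\]
After integration over $t$, these two terms contribute at most $\lambda_N\ell^{d/2}$ to $[O]$.

\emph{The term with $\mc U$.} Recall that $V_s(y)$ is orthogonal to affine functions of $\eta(y)$. Therefore
\[
|E_{\mu_s}[\Xi_sV_s(y)]|\le C\sum_{j\ne j'}|h^j_s(y)||h_s^{j'}(y)|.
\]
Also $|E_{\mu_s}[\Xi_s\bar\eta_s(y)]|\le C\sum_j|h^j_s(y)|$. By \eqref{kern} and \eqref{U},
\begin{align*}
\int_0^t|E_{\mu_s}[\Xi_s\mc U_s]|\,ds&\le CN^{-2}\ell^d\Big(1+\int_0^{T_N}(\ell^2+u)^{-d/2}du\Big)\\
&\le\lambda_N\ell^dN^{-2}g_N .
\end{align*}
This contributes at most $\lambda_N\ell^dN^{-\varepsilon}\le1$ to $[O]$.

\emph{The drift.} The function $\dot\Xi_s$ has two kinds of terms. In the first kind, one factor is replaced by \eqref{dec2} with $\ell'=\ell$. In the second kind, a set $\mc J$ of at least two factors is replaced by
\[
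\frac12\sum_{y\sim y'}\sum_ic_i(\eta(y))\prod_{j\in\mc J}\big(h^{j,i}_s(y')-h^{j,i}_s(y)\big),
\]
where $h^{j,i}$ is the $i$th component of $h^j$. By \eqref{kern}, the product is at most $C(\ell^2+u)^{-1}G_u(y-x-z_j)$ for any $j\in\mc J$. Substitute $\bm c=\bm\varphi+D\bar\eta+V$. The first piece gives a deterministic coefficient of size $C(\ell^2+u)^{-1}$. The other two give a sum of errors as in \eqref{dec2}, with a factor $\ell^{-d/2}\le\ell^{-1/4}$ to spare. Expand the untouched factors by \eqref{dec1}.

Now fix $u$, and regard $\dot\Xi_s\bm 1_{s+u\le T_N}$, taken with $t=s+u$, as a family indexed by $(x,s)$. We have written it as $C(\ell^2+u)^{-1}$ times a convex combination of families from the definitions of $\mathsf W_n$ and $\mathsf P_{n-1}$. The weights and shifts in this combination do not depend on $(x,s)$. Integrating over $u$ gives
\[
\mathsf P_n(\ell)\le\lambda_N\big(\ell^{d/2}+\mathsf W_n(\ell)+\mathsf P_{n-1}(\ell)\big).
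\]
Since $\mathsf P_0=0$, the lemma follows by induction on $n$.
\end{proof}

\subsection{Polynomial Approximation in Equilibrium}
Let $\ell$ and $\delta$ be as in Lemma \ref{WP}, and put $L=\lfloor\ell N^\delta\rfloor$. Fix $n$ sites and apply Section \ref{nest} with $R=\lfloor N^{\delta/(2n)}\rfloor$, so that $Rr_0\le L$. Let $\Lambda$ be the union of the cubes of radius $L^3\le b$ about the $n$ sites.

Fix $t\in[L^2,T_N]$ and put $t_0=t-L^2$. On each component of $\Lambda$ let $\mu$ have constant density, equal to the value of $\rho_{t_0}$ at one of its sites. For $s\in[t_0,t]$, the profile $\rho_s$ differs from this density by $O(L^3/N)$ on $\Lambda$. Hence the density of $\mu_s$ with respect to $\mu$ on $\Lambda$ is bounded in every $L^p(\mu)$.

The \emph{local process} is the zero range process on $\Lambda$ with all bonds leaving $\Lambda$ removed. It is reversible for $\mu$, and we call its semigroup $P_s$. We write $F_j=E[F|\mc F_{U_j}]$.

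For $r_0\le r\le Rr_0/10$ and $\theta>0$, cover $U_{2r}$ by disjoint cubes $B$ of side $\lceil\theta r\rceil$, with union $\tilde U\subset U_{3r}$. Let $\mc Q_r$ be the set of monomials of degree at most $n'$ in the components of the $\zeta'_B$, taken at a time $s\in[t_0,t]$. Its cardinality is bounded in terms of $n$, $\theta$ and $n'$.

\begin{lem}[Compactness]\label{comp}
Given $\epsilon>0$ there are $\theta,\kappa,n'$ and $C$ such that, for all $F$,
\[
\|F_{2r}\|^2\le\epsilon\big(r^2\mc D_{U_{10r}}(F_{10r})+\|F_{10r}\|^2\big)+C\sum_{Q\in\mc Q_r}\langle F,Q\rangle^2 .
\]
\end{lem}

\begin{proof}
Normalize the bracket to be one, and let $\tilde F=E[F|\mc F_{\tilde U}]$. We may centre $\zeta_B$ and $\zeta_B'$ under $\mu$, since this shifts them by a deterministic $o(1)$. Let $\zeta$ be the vector of all components of the $\zeta_B$.

For $x\in\tilde U$ put $y=x+7re_1\in U_{10r}\setminus\tilde U$. By \eqref{palm},
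\begin{equation}\label{split}
\nabla^i_x\tilde F=E[\nabla^i_xF_{10r}-\nabla^i_yF_{10r}|\mc F_{\tilde U}]+E\Big[\Big(\frac{c_i(\eta(y))}{\varphi_i}-1\Big)F_{10r}\Big|\mc F_{\tilde U}\Big].
\end{equation}
Telescope the first term along the segment from $x$ to $y$, and apply Bessel's inequality to the second. This gives
\begin{equation}\label{glauber}
\sum_{x\in\tilde U}\sum_i\|\nabla^i_x\tilde F\|^2\le C .
\end{equation}

Let $X$ be a component of $\zeta_B$, and let $\Phi=\tilde F^2\tanh X$. Then
\[
|\nabla_x^i\Phi|\le|B|^{-1/2}\tilde F^2+2|\tilde F||\nabla^i_x\tilde F|+|\nabla^i_x\tilde F|^2 .
\]
By Lemma \ref{site} and \eqref{glauber},
\[
E[X\Phi]\le C|B|^{-1/2}\sum_{x\in B}\sum_iE|\nabla_x^i\Phi|\le C .
\]
Since $X\tanh X\ge|X|-1$, it follows that $\|\tilde F\bm 1_{|\zeta|>\Gamma}\|^2\le C_\theta/\Gamma$ for every $\Gamma$. On the other hand, Lemma \ref{lsi} gives $\|(\tilde F-\Pi\tilde F)\bm 1_{|\zeta|\le\Gamma}\|^2\le C\theta^2$ for large $N$. Choose $\theta$ small, and then $\Gamma$ large, so that both norms are at most $\epsilon$.

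Next split every cube into $M$ numbered parts whose sizes differ by at most one. Let $\mc S$ be the union of the parts with one number, and let $F'=E[\tilde F|\mc F_{\tilde U\setminus\mc S}]$. By the Efron-Stein inequality, Lemma \ref{site} and \eqref{glauber}, some choice of the number gives $\|\tilde F-F'\|^2\le C/M$. Fix $M$ so that this is at most $\epsilon^2$.

Write $\zeta=\zeta^{\mc S}+\zeta^{\circ}$, separating the contribution of $\mc S$. Let $\mathfrak g$ and $\mathfrak g_{\mc S}$ be the centred Gaussian densities with the covariances of $\zeta$ and $\zeta^{\mc S}$. The variable $\zeta^{\mc S}$ is independent of $(F',\zeta^\circ)$. So the local limit theorem gives, uniformly over the values $z$ of $\zeta$ with $|z|\le\Gamma$,
\[
E[F'|\zeta=z]=\frac{E[F'\,\mathfrak g_{\mc S}(z-\zeta^\circ)]}{\mathfrak g(z)}+o(1).
\]
The fraction is bounded and Lipschitz on $|z|\le\Gamma$, with constants independent of $N$ and $F$. It therefore ranges over a fixed compact set of continuous functions.

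Polynomials are dense in Gaussian $L^2$, and $\zeta$ is asymptotically Gaussian with convergence of all moments. Both facts hold uniformly for densities in $\mc K$. Hence there is a polynomial $\mc P$, with degree and coefficients bounded independently of $N$ and $F$, such that $\|\tilde F-\mc P(\zeta)\|\le4\epsilon$. For $\kappa$ small, also $\|\mc P(\zeta)-\mc P(\zeta')\|\le\epsilon$. Thus
\[
\|F_{2r}\|^2\le\|\tilde F\|^2\le5\epsilon+\langle F,\mc P(\zeta')\rangle\le6\epsilon+C\sum_Q\langle F,Q\rangle^2.\qedhere
\]
\end{proof}

Below, $r$ runs over the $O(\log N)$ numbers $10^jr_0\le Rr_0/10$, and $I_r=[t-r^2,t]$. We write $Q_s$ for the monomial $Q$ taken at time $s$.

\begin{prop}\label{approx}
For $s\in I_\ell$ let $O_s$ be a product of at most $n-1$ fields $\xi_s(h)$ and one error, all of scale $\ell$ and centred at the given sites. For every $K'$ there are $\theta,\kappa,n',C$, depending only on $K',n,\delta$ and the model, and measurable functions $|a_{r,Q}(s)|\le C$, with the following property. For the local process started at time $t_0$, the variable
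\[
\mc R=\ell^{-2}\int_{I_\ell}O_s(\eta_s)\,ds-\ell^{-1/4}\sum_r\sum_{Q\in\mc Q_r}r^{-2}\int_{I_{2r}}a_{r,Q}(s)Q_s(\eta_s)\,ds
\]
satisfies $\|E[\mc R|\eta_{t_0}]\|\le N^{-K'}$.
\end{prop}

\begin{proof}
Let $F$ have finite support, and put $F^s=P_{s-t_0}F$. In this proof let $\sH_j(s)=\|F^s_j\|^2$ and $\sD_j(s)=\mc D_{U_j}(F^s_j)$, and define $\mc E(r)$ by \eqref{energy}. The global energy identity gives $\mc E(r)\le2\|F\|^2$ for $r\le Rr_0$.

For a bond from $x\in U_j$ to $y\notin U_j$, write $\nabla^i_xF^s_j=X+X'$ as in \eqref{split}, with $U_j$ in place of $\tilde U$ and $F^s$ in place of $F_{10r}$. Then
\[
\partial_s\sH_j=-2\sD_j-\sum_{x,y,i}\varphi_i\langle X+X',X\rangle\le-2\sD_j+C\sum_{x,y,i}\|X\|\|X'\| .
\]
Summed over $r\le j<2r$, the terms $\|X\|^2$ total at most $C\sD_{2r}$. By Bessel's inequality, the terms $\|X'\|^2$ total at most $C\sum_j(\sH_{j+1}-\sH_j)\le C\sH_{2r}$. Averaging over $j$ gives \eqref{flux}, and so \eqref{cacc}, without the terms in $\log N$.

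Insert Lemma \ref{comp}, with $\epsilon/C_\epsilon$ in place of $\epsilon$, and set
\[
\mathfrak m_r=\sum_{Q\in\mc Q_r}r^{-2}\int_{I_{2r}}|\langle F^s,Q_s\rangle|\,ds .
\]
Since $|\langle F^s,Q_s\rangle|\le C\mc E(10r)^{1/2}$ on $I_{2r}$, we obtain
\[
\mc E(r)\le C\epsilon\,\mc E(10r)+C'\mc E(10r)^{1/2}\mathfrak m_r\le(C+1)\epsilon\,\mc E(10r)+C''\mathfrak m_r^2 ,
\]
where $C$ does not depend on $\epsilon$. There are at least $(\log N)/C$ scales. So for $\epsilon$ small enough, iteration gives
\begin{equation}\label{three}
\mc E(r_0)^{1/2}\le N^{-K'-1}\|F\|+C\sum_r\mathfrak m_r .
\end{equation}

Now cover the support of $O_s$ by disjoint cubes of side $\lfloor\ell^{3/4}\rfloor$ inside $U_{r_0}$, and use the corresponding $\Pi$ and $\mc G$. Write $O_s=\Xi W$, where $W$ is the error. All moments of $\Xi$ and $W$ under $\mu$ are bounded, and $\mu(\mc G^c)$ is negligible.

Replacing each bump by its averages over the cubes changes $\Xi$ by $O(\ell^{-1/4})$ in $L^4(\mu)$, and turns it into a function of the counts. By Lemma \ref{ens}(b), $\bm 1_{\mc G}\Pi W$ is $O(\ell^{-1/4})$ in $L^4(\mu)$. Hence $\|\bm 1_{\mc G}\Pi O_s\|\le C\ell^{-1/4}$. Lemma \ref{lsi} now gives
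\[
|\langle F^s,O_s\rangle|\le C\ell^{3/4}\sD_{r_0}(s)^{1/2}+C\ell^{-1/4}\sH_{r_0}(s)^{1/2}.
\]
Integrate over $I_\ell$, and use reversibility and \eqref{three}. We find
\begin{equation}\label{dual}
\Big|\Big\langle F,\ \ell^{-2}\int_{I_\ell}P_{s-t_0}O_s\,ds\Big\rangle\Big|\le N^{-K'}\|F\|+C\ell^{-1/4}\sum_r\mathfrak m_r .
\end{equation}
By density this holds for all $F\in L^2(\mu)$.

The right side of \eqref{dual} is the support function of a weakly compact convex set. This set consists of the elements
\[
e+\ell^{-1/4}\sum_{r,Q}r^{-2}\int_{I_{2r}}a_{r,Q}(s)P_{s-t_0}Q_s\,ds,\qquad\|e\|\le N^{-K'},\quad|a_{r,Q}|\le C .
\]
By the Hahn-Banach theorem it contains $\ell^{-2}\int_{I_\ell}P_{s-t_0}O_s\,ds$, which is the assertion.
\end{proof}

\subsection{From Errors to Polynomials}

\begin{proof}[Proof of Lemma \ref{WP}]
Take a family $O$ as in the definition of $\mathsf W_n(\ell)$. For each $x$, and each time $t=T_N-i\ell^2\ge L^2$ with $i\in\bb N$, apply Proposition \ref{approx} to the sites $x+z_j$. The value of $K'$ is fixed below. Call the resulting variable $\mc R_{x,t}$, now evaluated along the true process. Then $\mc I(O)$ is the sum of three parts: the polynomial terms, the remainder $N^{-d/2-2}\ell^2\sum_{x,t}\mc R_{x,t}$, and an integral over an initial interval of length less than $L^2$. We split $\mc I^\mu(O)$ in the same way.

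\emph{The polynomial terms.} The shifts $z_j$ are fixed, so the scales $r$ and the cubes $B$ can be chosen by translation in $x$. For each $s$ we have $\sum_t\ell^2r^{-2}\bm 1_{s\in I_{2r}}\le C$. So each pair $(r,Q)$ produces a constant multiple of a family from the definition of $\mathsf P_{n'}(r)$. Together they contribute at most $\lambda_N\ell^{-1/4}\max_r\mathsf P_{n'}(r)$.

\emph{Coupling.} Construct the process from independent Poisson processes of intensity $\frac12ds\,dv$ on $[0,\infty)^2$, one for each ordered bond $(y,y')$. A point $(s,v)$ moves a particle of colour $i$ from $y$ to $y'$ if $\sum_{j<i}c_j\le v<\sum_{j\le i}c_j$ at $y$. Run the local process on $\Lambda$ from $\eta_{t_0}|_\Lambda$ with the same points, and let $\mc R^\Lambda_{x,t}$ be the value of $\mc R$ for it.

By Proposition \ref{LEP} and Cauchy-Schwarz, for $\mc A\in\mc F_\Lambda$,
\begin{equation}\label{transfer}
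\bb P(\eta_{t_0}\in\mc A)\le N^{-K}+N^{C(n,K)}\mu(\mc A)^{1/2}.
\end{equation}
For the stationary local process, the expected number of entrances during $[t_0,t]$ into the set where some site holds more than $\log^3N$ particles is negligible. By \eqref{transfer} and Proposition \ref{LEP}, both coupled processes avoid this set with overwhelming probability.

While they do so, a discrepancy can spread only through points with $v\le C\log^3N$. Discrepancies arise at the boundary of $\Lambda$. To affect $\mc R$, one must cross at least $L^3/2$ bonds within time $L^2$, and counting paths shows that this has negligible probability. Hence $\mc R_{x,t}=\mc R^\Lambda_{x,t}$ with overwhelming probability. The difference is then negligible in every $L^p$, and by \eqref{mom} both variables have moments bounded by $\lambda_N$.

\emph{Fluctuations of the remainder.} Let $e_{x,t}=\bb E[\mc R^\Lambda_{x,t}|\eta_{t_0}]$. Take $K=4p(d+2)$ and $K'=2K+C(n,K)$. Proposition \ref{approx} and \eqref{transfer} give $\bb P(|e_{x,t}|>N^{-K})\le2N^{-K}$. By H\"older's inequality, $\|e_{x,t}\|_{L^p(\bb P)}\le N^{-2d-3}$. So these terms contribute $o(1)$ to both parts of $[O]$.

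Divide the pairs $(x,t)$ into at most $CL^{3d+2}$ classes, as follows. Two pairs in one class have either disjoint time intervals $(t_0,t]$, or the same $t$ and disjoint sets $\Lambda$. Within a class, order the pairs first by $t$ and then by $x$. The variables $\mc R^\Lambda_{x,t}-e_{x,t}$ are then martingale differences. By Burkholder's inequality their contribution to $[O]$ is at most
\[
\lambda_NN^{-d/2-2}\ell^2\big(L^{3d+2}N^{d+2}\ell^{-2}\big)^{1/2}\le\lambda_NN^{-1}L^{2d+2}=o(1).
\]

\emph{The remainder in $\mc I^\mu$.} Write $\mc R=\int_{t_0}^t\mc R_s(\eta_s)\,ds$, so that $\int\|\mc R_s\|_{L^4(\mu)}ds\le\lambda_N$. By Proposition \ref{approx},
\[
\Big|\int E_{\mu_{t_0}}[P_{s-t_0}\mc R_s]\,ds\Big|\le CN^{-K'}.
\]
To compare this with $\int E_{\mu_s}\mc R_s\,ds$, use
\[
\partial_vE_{\mu_v}[P_{s-v}\mc R_s]=-E_{\mu_v}[\mc U^\Lambda_v\,P_{s-v}\mc R_s].
\]
Here $\mc U_v^\Lambda$ consists of the terms of \eqref{U} with $y\in\Lambda$, together with terms $O(N^{-1})(c_i(\eta(y))-\varphi_i)$ at the boundary sites of $\Lambda$.

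The terms of the first kind contribute at most $CN^{-2}|\Lambda|\,\|\mc R_s\|_{L^4(\mu)}$. By \eqref{palm}, a boundary term contributes a bounded multiple of $E_{\mu_v}[\nabla^i_yP_{s-v}\mc R_s]$. This is negligible, by the coupling argument applied to two local processes which differ by one particle at $y$. Therefore
\[
\Big|\int E_{\mu_s}\mc R_s\,ds\Big|\le\lambda_NL^{3d+2}N^{-2}.
\]
The contribution to $[O]$ is at most $\lambda_NL^{3d+2}N^{-\varepsilon}=o(1)$.

\emph{The initial interval.} Couple with the local processes started at time $0$. They are independent for disjoint sets $\Lambda$, because $\mu_0$ is a product measure. Division into classes bounds the first part of the seminorm by $\lambda_NN^{-2}L^{2+3d/2}$. By \eqref{mom}, the second part is at most $\lambda_NL^2N^{-\varepsilon}$. Both are $o(1)$, which completes the proof.
\end{proof}

\section{Colour Density Fluctuations}\label{sec:end}

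We now prove Theorem \ref{main}.

\subsection{The Mean}
Solve \eqref{back} with terminal value $f(\cdot/N)$ at time $tN^2$. Then $|\partial^\alpha h_s|\le CN^{-|\alpha|}\|f\|_{C^3}$ for $|\alpha|\le3$. Integrate \eqref{drift} in time, multiply by $N^{-d/2}$, and take expectations. The first two terms give $C\|f\|_{C^3}\bb EZ$ for some $Z$ as in Theorem \ref{BG}. The third gives $O(N^{d/2-2}\|f\|_{C^3})$. Since $\bb E\xi_0(h_0)=0$, this proves the bound in (b).

For $d\le3$ and small $\varepsilon$ we have $\omega_N\to0$. Also $\|f\|_{C^3}\le C\|f\|_{\mc H_m}$. So the two centrings differ by $o(1)$ in $\mc H_{-m}^k$, uniformly in time.

\subsection{Identifying the Drift}
From now on time is macroscopic and $\varepsilon=1/2$. Let $\mc A_s=\frac12D(\bm\rho(s,\cdot))^T\Delta$, and fix $m'$ with $\max(3+d/2,m-1)<m'<m$. Write Dynkin's formula for $\sum_xf(x/N)\cdot\eta(x)$, substitute $\bm c=\bm\varphi+D\bar\eta+V$, and subtract the $\bb P$-mean. For any initial law this gives
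\begin{equation}\label{semi}
\langle Y^N_t,f\rangle=\langle Y^N_0,f\rangle+\int_0^t\langle Y^N_s,\mc A_sf\rangle\,ds+\langle M^N_t,f\rangle+\langle Z^N_t,f\rangle .
\end{equation}
Here $M^N$ is a martingale, and $\langle Z_t^N,f\rangle=C\|f\|_{C^3}(Z-\bb EZ)$ for some $Z$ as in Theorem \ref{BG}.

Summing over the Fourier basis shows that every $L^p(\bb P)$ norm of $\|Z^N_t\|_{-m'}$ is $O(N^{-\beta/6})$, uniformly in $t$. With overwhelming probability, $Z^N$ is Lipschitz in $t$ with a constant polynomial in $N$. A union bound over a time grid then gives $\sup_t\|Z^N_t\|_{-m'}\le N^{-\beta/7}$ with overwhelming $\bb P$-probability.

By (H) and the entropy inequality, the process started from $\pi^N$ satisfies
\begin{equation}\label{change}
\bb P_{\pi^N}(\mc B)\le\frac{C\log N}{\log(1/\bb P(\mc B))}
\end{equation}
for every event $\mc B$. So events which are negligible under $\bb P$ have vanishing probability under $\bb P_{\pi^N}$. In particular $\sup_t\|Z^N_t\|_{-m'}\to0$ in $\bb P_{\pi^N}$-probability.

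\subsection{Quadratic Variation}
The predictable variation of $\langle M^N_t,f\rangle$ is
\[
\frac1{2N^d}\int_0^t\sum_{x\sim y}\sum_ic_i(\eta_{sN^2}(x))\,N^2\big[f^i(y/N)-f^i(x/N)\big]^2ds .
\]
Replacing $c_i$ by $\varphi_i$ produces an error $C_fN^{-d/2}\ell^{1/4}Z$, with $\ell$ and $Z$ as in Theorem \ref{BG}. This error is $o(1)$ with overwhelming $\bb P$-probability. By \eqref{change}, the variation converges in $\bb P_{\pi^N}$-probability to
\[
\int_0^t\int_{\bb T^d}\sum_i\varphi_i(\bm\rho)|\nabla f^i|^2\,du\,ds .
\]
The jumps are $O(N^{-d/2-1})$. Apply the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, conditionally on $\eta_0$. It shows that every finite collection of Fourier coefficients of $M^N$ converges, as a process, to the corresponding coefficients of the martingale term $M$ of \eqref{OU}. The convergence is joint with that of $Y_0^N$, and $M$ is independent of $Y_0$.

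\subsection{Tightness and Conclusion}
By (H), the expected number of particles is $O(N^d)$. For a Fourier mode $f$ of frequency $z$, Doob's inequality therefore gives
\[
\bb E_{\pi^N}\sup_{t\le T}\langle M^N_t,f\rangle^2\le C|z|^2 .
\]
Since $m'>1+d/2$, the high modes are uniformly small in $\mc H_{-m'}^k$. Hence $X^N=M^N+Z^N$ converges to the continuous process $M$ in $D([0,T],\mc H^k_{-m'})$, jointly with $Y^N_0$.

Let $s\mapsto\mc P_{s,t}f$ solve $\partial_sh+\mc A_sh=0$ with $h_t=f$. Solving \eqref{semi} gives
\[
\langle Y^N_t,f\rangle=\langle Y_0^N,\mc P_{0,t}f\rangle+\langle X^N_t,f\rangle+\int_0^t\langle X^N_s,\mc A_s\mc P_{s,t}f\rangle\,ds .
\]
The operators $\mc P_{0,t}$ are bounded on $\mc H_m^k$, and parabolic smoothing gives
\[
\|\mc A_s\mc P_{s,t}f\|_{m'}\le C(t-s)^{-1+(m-m')/2}\|f\|_m .
\]
Thus $Y^N$ is the image of $(Y^N_0,X^N)$ under a fixed linear map, which is continuous for the uniform norms in time and takes values in $\mc H^k_{-m}$-valued paths. The same map sends $(Y_0,M)$ to the unique solution of \eqref{OU}, which has continuous paths. The continuous mapping theorem completes the proof of Theorem \ref{main}. \qed

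\end{document}
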